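\documentclass[11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath}
\usepackage[utf8]{inputenc}
\usepackage[hidelinks]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\frakS}{\mathfrak{S}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\dom}{\mathrm{dom}}
\newcommand{\op}{\mathrm{open}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Log}{Log}

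\newtheorem{theo}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{coro}[subsubsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[subsubsection]{Definition}
\newtheorem{rema}[subsubsection]{Remark}
\newtheorem{nota}[subsubsection]{Notation}

\begin{document}

\title[Minimal slopes and the pro-$p$ anabelian conjecture]{Minimal slopes of $F$-isocrystals and the pro-$p$ anabelian Hom-conjecture in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a finitely generated extension of $\overline{\F}_p$ and let $Y$ be a non-isotrivial smooth projective curve over $k$. Suppose that $Y$ has $p$-rank at least $2$ and that, geometrically, it dominates no curve of smaller genus with the same $p$-rank. We prove that every Galois-equivariant open homomorphism from the geometric pro-$p$ fundamental group of a smooth projective variety to that of $Y$ comes from a morphism, unique up to Frobenius. The conditions on the $p$-rank are also necessary. This is a non-abelian form of Kedlaya's minimal slope conjecture and an analogue of Mochizuki's theorem in equal characteristic. As an application, we prove the Hom-form of Grothendieck's anabelian conjecture for morphisms from smooth projective varieties to arbitrary non-isotrivial projective hyperbolic curves over $k$.
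\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Minimal slopes and pro-\texorpdfstring{$p$}{p} fundamental groups}
Let $\F$ be an algebraic closure of $\F_p$ and let $k$ be a finitely generated extension of $\F$, with algebraic closure $K$ and absolute Galois group $\Gamma_k$. The $p$-adic Tate module of an abelian variety over $k$ accounts only for the unit-root part of its crystalline cohomology. Kedlaya's \textit{minimal slope conjecture} \cite[Remark 5.14]{Ked22} predicted that the other slopes can nevertheless be recovered: an irreducible overconvergent $F$-isocrystal should be determined by its subobject of minimal slope. Ambrosi and D'Addezio \cite{AD22} proved a first case by studying maximal tori of monodromy groups, and deduced a finiteness theorem for torsion points over $k^{\perf}$. The conjecture was then settled by Tsuzuki \cite{Tsu23} over curves and over finite fields, and by D'Addezio \cite{DA23} in general.

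We ask the corresponding non-abelian question. For a smooth projective variety $X$ over $k$, let $\Pi(X)$ be the étale fundamental group of $X_K$ and let $\pi(X)$ be its maximal pro-$p$ quotient. Both carry an outer action of $\Gamma_k$. If $Y$ is a curve, then $\pi(Y)$ is a free pro-$p$ group whose rank $\gamma(Y)$ is the $p$-rank of $Y$. It is the unit-root part of the fundamental group, and it may have two generators while the genus is arbitrarily large. Does it determine the curve, and the morphisms to it?

Since fundamental groups do not see Frobenius, morphisms have to be considered on the perfection $X^{\perf}$ of $X$. We write
$$\Hom_k^{\dom}(X^{\perf},Y)=\varinjlim_m\Hom_k^{\dom}(X,Y^{(m)})$$
for the set of dominant ones, where $Y^{(m)}$ is the twist of $Y$ by the $p^m$-power Frobenius. We write $\Hom^{\op}_{\Gamma_k}(\pi(X),\pi(Y))$ for the set of $\Gamma_k$-invariant $\pi(Y)$-conjugacy classes of homomorphisms with open image.

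\begin{defi}
A smooth projective curve $Y$ is \textit{$p$-minimal} if $\gamma(Y)\geq2$ and $\gamma(Z)<\gamma(Y)$ for every curve $Z$ over $K$ of smaller genus which is dominated by $Y_K$.
\end{defi}

Ordinary curves of genus at least $2$ are $p$-minimal. So is every curve of $p$-rank at least $2$ whose Jacobian has no geometric isogeny factor of $p$-rank $0$, for example because it is geometrically simple. Our main result determines all the non-isotrivial curves for which the question has a positive answer.

\begin{theo}[Theorem \ref{main:t}]\label{i-main:t}
Let $Y$ be a non-isotrivial smooth projective curve over $k$. The following are equivalent.
\begin{itemize}
\item[(i)] The curve $Y$ is $p$-minimal.
\item[(ii)] For every finite extension $k'/k$ and every smooth projective variety $X$ over $k'$, the natural map
$$\Hom_{k'}^{\dom}(X^{\perf},Y_{k'})\to\Hom^{\op}_{\Gamma_{k'}}(\pi(X),\pi(Y))$$
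is bijective.
\end{itemize}
\end{theo}

There is no assumption on the dimension or on the slopes of $X$, and $Y$ need not be ordinary. For isomorphisms we get the following.

\begin{coro}[Corollary \ref{isom:c}]
Let $X$ and $Y$ be $p$-minimal curves over $k$, with $Y$ non-isotrivial. Every $\Gamma_k$-equivariant outer isomorphism $\pi(X)\simeq\pi(Y)$ is induced by a $k$-isomorphism $X^{(n)}\simeq Y^{(m)}$ for some $m,n\geq0$.
\end{coro}

\subsection{Grothendieck's conjecture}
By a theorem of Raynaud, every curve of genus at least $2$ has many $p$-minimal étale covers (Lemma \ref{cofinal:l}). For the whole fundamental group we can therefore remove the conditions on the $p$-rank.

\begin{theo}[Theorem \ref{profinite:t}]\label{i-profinite:t}
Let $Y$ be a non-isotrivial smooth projective curve of genus at least $2$ over $k$. For every smooth projective variety $X$ over $k$, the natural map
$$\Hom_k^{\dom}(X^{\perf},Y)\to\Hom^{\op}_{\Gamma_k}(\Pi(X),\Pi(Y))$$
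is bijective.
\end{theo}

Taking Galois invariants, we find that the bijections of Theorems \ref{i-main:t} and \ref{i-profinite:t} hold over finitely generated extensions of $\F_p$ as well.

\begin{rema}
Grothendieck formulated his conjecture in characteristic $0$ \cite{Gro97}. Mochizuki proved its Hom-form for pro-$p$ groups over sub-$p$-adic fields \cite[Theorem A]{Moc99}, and his theorem is the model for Theorem \ref{i-main:t}. In characteristic $p$, the Isom-form is due to Tamagawa \cite{Tam97} and Mochizuki \cite{Moc07} over finite fields, and to Stix \cite{Sti02a}, \cite{Sti02b} for non-isotrivial curves over finitely generated fields. Versions for prime-to-$p$ quotients were obtained by Sa\"idi--Tamagawa \cite{ST09} and Tsujimura \cite{Tsj24}. These theorems concern isomorphisms, and they use the Frobenius of a finite constant field and primes other than $p$. For homomorphisms, Sa\"idi--Tamagawa \cite{ST11} treat a certain class of maps between Galois groups of global function fields. Theorem \ref{i-main:t} uses only geometric monodromy and only the prime $p$. We prove nothing about isotrivial curves.
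\end{rema}

\subsection{Kodaira--Spencer pairings}
Mochizuki recovers the differential forms of a curve from the Hodge--Tate decomposition, and he uses Chern classes in $H^2$ to recognise the Galois sections which come from points. Here $\pi(Y)$ is free and $\Gamma_k$ has $p$-cohomological dimension at most $1$. We do not use sections.

Let $C$ be a curve and let $C_n\to C$ be an étale tower with group $T\simeq\Z_p^r$. The homology of $C_n$ with coefficients in $\F_p$ is the space of regular logarithmic $1$-forms. A derivation of $k$ gives a Kodaira--Spencer class $\xi$, hence a pairing $\langle\xi,\eta\theta\rangle$ on these forms. The minimal slope theorem shows that an equivariant homomorphism $\pi(X)\to\pi(Y)$ forces many equalities between the pairings of $X$ and of $Y$ (Proposition \ref{relation:p}).

The new ingredient is Theorem \ref{key:t}: the pairing of two trace-compatible systems of logarithmic forms already determines the \textit{difference surface} $C-C$ inside a suitable abelian variety. The reason is that the characters of $T$ form a formal torus which is Zariski dense in the dual abelian variety. We deduce from this density that a single linear relation between germs of forms generates a whole module of relations (Proposition \ref{density:p}).

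This gives an inclusion $Y-Y\subseteq X-X$ on all sufficiently large $p$-covers. Together, the inclusions produce a correspondence between $Y\times Y$ and $X\times X$. A lemma on free pro-$p$ groups then extracts a correspondence between $Y$ and $X$, which is the graph of the required morphism.

\subsection{Organization of the paper}
In §\ref{forms:s} we study logarithmic forms in abelian towers. In §\ref{slopes:s} we apply the minimal slope theorem, and in §\ref{towers:s} we pass from abelian to non-abelian towers. Theorems \ref{i-main:t} and \ref{i-profinite:t} are proved in §\ref{proof:s}.

\subsection{Notation}
\subsubsection{}
Varieties are geometrically connected, and curves are smooth and projective. A curve is \textit{isotrivial} if over $K$ it is the base change of a curve over $\F$. We write $k^{\sep}$ for the separable closure of $k$ in $K$. In §\ref{forms:s} and §\ref{towers:s} everything is defined over $K$.

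\subsubsection{}
Homomorphisms of profinite groups are continuous and subgroups are closed. We write $\alpha\sim\beta$ when two homomorphisms differ by an inner automorphism of the target. For a pro-$p$ group $G$, a \textit{$G$-variety} is a smooth projective variety $V$ with a surjection $\psi:\pi(V)\to G$. Equivalently, it is endowed with a connected pro-étale Galois cover $\widetilde V\to V$ with group $G$.

\subsubsection{}\label{free:ss}
For a curve $C$, the group $\pi(C)$ is free by a theorem of Shafarevich (see \cite{Cre84}). Let $G$ be a free pro-$p$ group of finite rank $r\geq2$. Its subgroups are free, its centre is trivial, and an open subgroup of index $d$ has rank $d(r-1)+1$ \cite{RZ10}. We will use three consequences. First, $x^m=y^m$ with $m\geq 1$ implies $x=y$, so two homomorphisms to $G$ which agree on an open subgroup are equal. Second, open subgroups have trivial centraliser. Third, for every open normal subgroup $N$, the group $G/N$ acts faithfully on $N^{\ab}$.

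\section{Logarithmic forms in abelian towers}\label{forms:s}

In this section $T$ is a free $\Z_p$-module of finite rank $r\geq1$. We put $T_n:=T/p^nT$ and $R:=\varprojlim K[T_n]$, a power series ring in $r$ variables. A $T$-variety $V$ has a tower of connected Galois covers $V_n\to V$ with groups $T_n$.

\subsection{A density theorem on abelian varieties}

\begin{defi}\label{nondeg:d}
An abelian $T$-variety $A$ is \textit{non-degenerate} if $\psi$ is non-trivial on $\pi(B)$ for every non-zero abelian subvariety $B\subseteq A$.
\end{defi}

Since $T$ is torsion-free, every abelian $T$-variety $A$ has a largest abelian subvariety $B$ on which $\psi$ is trivial. Then $A/B$ is a non-degenerate $T$-variety, which we call the \textit{non-degenerate quotient} of $A$.

Let $A$ be an abelian $T$-variety and choose compatible origins on the covers $A_n$. Thus $A_n\to A$ is an isogeny with kernel $T_n$. Let $\calM$ be a coherent sheaf on $A$ and let $\widehat M$ be its completed stalk at $0$. A section $s_n$ of the inverse image of $\calM$ on $A_n$ has a germ $s_{n,g}\in\widehat M$ at every $g\in T_n$.

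\begin{prop}\label{density:p}
Suppose that $A$ is non-degenerate. Let $s_n\in H^0(A_n,\calM)$ be sections compatible under the trace maps, and let $\Lambda\subseteq\widehat M$ be the closure of the $K$-span of all the germs $s_{n,g}$. There exists $a\geq0$ such that $f^{p^a}\Lambda\subseteq\Lambda$ for every $f\in\widehat\calO_{A,0}$.
\end{prop}

\begin{proof}
The direct image $\calL_n$ of $\calO_{A_n}$ is an invertible $\calO_A\otimes K[T_n]$-module, and the trace identifies $\calL_{n+1}\otimes_{K[T_{n+1}]}K[T_n]$ with $\calL_n$. We obtain a line bundle $\calL$ on $A_R$, trivial on the closed fibre, and $(s_n)$ defines a section $s$ of $\calM\otimes\calL$. The origins of the $A_n$ trivialise $\calL$ on every infinitesimal neighbourhood of $0$. In this trivialisation the $s_{n,g}$ are the coefficients of $s$ over $K[T_n]$.

Let $W$ be the dual of $A$, let $\calP$ be the Poincaré bundle, and let $\tau:\Spec R\to W$ classify $\calL$. We claim that $\tau$ is dominant. Its restriction to each finite group scheme $\Spec K[T_n]$ is a homomorphism and $R$ is a domain, so its schematic image is an abelian subvariety $W'$. Every $\calL_n$ is trivial on the abelian subvariety $B\subseteq A$ dual to $W/W'$. Hence the covers $A_n$ split over $B$, and $B=0$ by non-degeneracy.

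Let $H_j$ be the kernel of the relative Frobenius $F^j:A\to A^{(j)}$ and let $W_j\to W$ be the dual isogeny. Its kernel is the Cartier dual $H_j^D$. As $A^{(j)}$ is again a $T$-variety, the same construction gives compatible lifts $\tau_j:\Spec R\to W_j$ of $\tau$. They are dominant, so the function fields $K_j:=K(W_j)$ form an increasing sequence of subfields of $Q:=\mathrm{Frac}(R)$.

Put $U:=H^0(A_{K_0},\calM\otimes\calP)$. This is a finite-dimensional $K_0$-vector space and $s\in U\otimes Q$. Let $U_j$ be the smallest $K_j$-subspace of $U\otimes K_j$ whose $Q$-span contains $s$. We have $U_{j+1}\subseteq U_j\otimes K_{j+1}$, so there is an $a$ such that equality holds for all $j\geq a$. We replace $(A,\calM)$ with $(A^{(a)},F^a_*\calM)$. This does not change $\widehat M$ or $\Lambda$. It replaces $\widehat\calO_{A,0}$ with its subring of $p^a$-th powers and, by the projection formula, $U$ with $U\otimes K_a$. We may therefore assume that $U_j=U_0\otimes K_j$ for every $j$, and we have to prove that $\Lambda$ is a submodule.

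It suffices to show that the image $\Lambda_j$ of $\Lambda$ in $M_j:=H^0(H_j,\calM|_{H_j})$ is a submodule for every $j$. The inverse image of $\calP$ on $A\times W_j$ comes from the Poincaré bundle of $A^{(j)}\times W_j$, so it is trivialised on $H_j\times W_j$. This gives a $K_j$-linear map
$$\ev:U\otimes K_j\to M_j\otimes_KK_j.$$
The pullback of this trivialisation by $\tau_j$ is the one used above. Hence $\Lambda_j$ is the smallest subspace of $M_j$ such that $\ev(s)\in\Lambda_j\otimes Q$. By the definition of $U_j$ and the equality $U_j=U_0\otimes K_j$, it is also the smallest subspace such that $\ev(U_0)\subseteq\Lambda_j\otimes K_j$.

Translation on $W_j$ by a scheme-valued point $\chi$ of $H_j^D$ multiplies the trivialisation by the character $\chi^{\pm1}$ of $H_j$; this is how the kernel of the dual isogeny is identified with $H_j^D$ \cite[§15]{Mum70}. An element $u\in U_0$ is defined over $K_0$. Therefore $\ev(u)$, viewed as a rational map from $W_j$ to $M_j$, is $H_j^D$-equivariant, where characters act on $M_j$ by multiplication. It follows that $\Lambda_j$ is a subrepresentation of $H_j^D$. By Cartier duality, this means that it is an $\calO(H_j)$-submodule.
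\end{proof}

\begin{rema}
The exchange of Frobenius and Verschiebung under the Fourier--Mukai transform is also the basis of the generic vanishing theory of Hacon--Patakfalvi \cite{HP16} and Baudin \cite{Bau25}, which suggested Proposition \ref{density:p}.
\end{rema}

\subsection{Forms along the diagonal}
Let $C$ be a curve with canonical bundle $\omega$ and let $\widehat\Delta_C$ be the formal completion of $C\times C$ along the diagonal $\Delta$. We put
$$O(C):=H^0(\widehat\Delta_C,\calO),\qquad M(C):=H^0(\widehat\Delta_C,\omega\boxtimes\omega),$$
with the topology given by the order of vanishing along $\Delta$. We denote by $\kappa$ the Cartier operator on forms of top degree. It acts continuously on $M(C)$ and satisfies $\kappa(b^pm)=b\kappa(m)$. For $\xi\in H^1(C,\omega^{-1})$, Serre duality defines a continuous linear form
$$\lambda_\xi:M(C)\to K,\qquad \lambda_\xi(m):=\langle\xi,m|_\Delta\rangle.$$

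\begin{lemm}\label{diagonal:l}
Suppose that $C$ has genus at least $2$. If $\xi\neq0$ and $0\neq m\in M(C)$, there exist $b\in O(C)$ and $n\geq0$ such that $\lambda_\xi(\kappa^n(bm))\neq0$.
\end{lemm}

\begin{proof}
Let $j-1$ be the order of $m$ along $\Delta$, let $\overline m\in H^0(C,\omega^{j+1})$ be its leading term, and let $Z$ be the divisor of $\overline m$. Take $q=p^n>j$. Since $H^1(C,\omega^i)=0$ for $i\geq2$, every $\overline b\in H^0(C,\omega^{q-j})$ lifts to an element $b\in O(C)$ of order at least $q-j$. If $x$ is a local coordinate on $C$ and $t$ is the difference of its two inverse images, then
$$\kappa^n\big(t^{q-1}(u(x)+O(t))\,dx\wedge dt\big)\equiv\kappa^n(u(x)dx)\wedge dt \pmod t.$$
Thus $\kappa^n(bm)|_\Delta$ is the image of $\overline b\,\overline m$ under the Cartier operator $H^0(\omega\otimes F^{n*}\omega)\to H^0(\omega^2)$. This operator is adjoint to Frobenius, so
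$$\lambda_\xi(\kappa^n(bm))^q=\langle F^{n*}\xi,\overline b\,\overline m\rangle.$$
The products $\overline b\,\overline m$ fill $H^0(\omega^{q+1}(-Z))$. By Serre duality, it is enough to show that $F^{n*}:H^1(\omega^{-1})\to H^1(\omega^{-q}(Z))$ is injective for large $n$.

For $0\leq i\leq n$ put $Z_i:=\lfloor Z/p^{n-i}\rfloor$ and $L_i:=\omega^{-p^i}(Z_i)$. For $i\geq1$, the canonical connection gives an exact sequence
$$0\to L_{i-1}\to F_*L_i\to F_*\big(\omega^{1-p^i}(2Z_i)\big).$$
The divisor $Z_i$ vanishes unless $p^i\geq p^n/\deg Z$. Hence, if $n$ is large, $Z_0=0$ and all the line bundles $\omega^{1-p^i}(2Z_i)$ with $i\geq1$ have negative degree. The cokernel of $L_{i-1}\to F_*L_i$ then has no sections, and each map $H^1(L_{i-1})\to H^1(L_i)$ is injective.
\end{proof}

\subsection{Pairings and difference surfaces}

\begin{nota}\label{log:n}
For a curve $C$ we put $\Log(C):=H^0(C,\omega)^{\kappa=1}$. Under Serre duality, this $\F_p$-vector space is dual to $H^1(C,\F_p)\subseteq H^1(C,\calO)$ and orthogonal to the Frobenius-nilpotent part of $H^1(C,\calO)$ \cite{Ser58}. Thus
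$$\Log(C)=\pi(C)^{\ab}/p,$$
and the trace of forms corresponds to the direct image in homology. For a $T$-curve $C$, let $\Log_\infty(C)$ be the direct limit of the $\Log(C_n)$ under inverse image, and let $\Log^\infty(C)$ be their inverse limit under the trace. Given $\xi\in H^1(C,\omega^{-1})$, with inverse image $\xi_n$ on $C_n$, we define
$$\Log_\infty(C)\times\Log^\infty(C)\to K,\qquad \langle\eta,\theta\rangle_\xi:=\langle\xi_n,\eta\,\theta_n\rangle\quad\text{for }\eta\in\Log(C_n).$$
This pairing is independent of $n$ by the projection formula, and it is $T$-invariant.
\end{nota}

The following standard argument of Iwasawa theory produces trace-compatible systems.

\begin{lemm}\label{norms:l}
Let $S$ be a discrete $\F_p[[T]]$-module such that $S^T$ is finite and $\dim S^{p^nT}\geq p^{nr}$ for all $n$. The inverse limit of the $S^{p^nT}$ under the trace maps is non-zero. In particular, $\Log^\infty(C)\neq0$ for every $T$-curve $C$ with $\gamma(C)\geq2$.
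\end{lemm}

\begin{proof}
The Pontryagin dual $S^\vee$ is finitely generated by Nakayama's lemma. Its $p^nT$-coinvariants are killed by the $rp^n$-th power of the maximal ideal. If $S^\vee$ were torsion, their dimension would be $O(p^{n(r-1)})$. Hence there is a non-zero linear map $S^\vee\to\F_p[[T]]$. Its dual is a non-zero equivariant map from the locally constant functions on $T$ to $S$. The images of the characteristic functions of the subgroups $p^nT$ form the required system. For the last assertion, note that $\Log(C_n)=\Log_\infty(C)^{p^nT}$ has dimension $p^{nr}(\gamma(C)-1)+1$.
\end{proof}

\begin{defi}\label{separating:d}
For $T$-curves $C$ and $C'$, we denote by $A(C)$ and $A(C,C')$ the non-degenerate quotients of the Jacobian $J_C$ and of $J_C\times J_{C'}$. The natural map $A(C)\to A(C,C')$ has finite kernel. We write $\nu$ for an Abel--Jacobi map from $C$ to either of these abelian varieties, and we put $\delta(x,y):=\nu(x)-\nu(y)$. The image of $\delta$ is denoted by $C-C$. We say that $C$ is \textit{separating} if $\delta:C\times C\to A(C)$ is generically injective on points.
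\end{defi}

\begin{theo}\label{key:t}
Let $C$ be a separating $T$-curve of genus at least $2$. Let $\xi\in H^1(C,\omega^{-1})$ and $\eta,\theta\in\Log^\infty(C)$ be non-zero.
\begin{itemize}
\item[(i)] The numbers $\langle g^*\eta_n,\theta\rangle_\xi$, for $n\geq0$ and $g\in T_n$, are not all zero.
\item[(ii)] Let $C'$ be any $T$-curve, $\xi'\in H^1(C',\omega^{-1})$ and $\eta',\theta'\in\Log^\infty(C')$. If
$$\langle g^*\eta_n,\theta\rangle_\xi=\langle g^*\eta'_n,\theta'\rangle_{\xi'}$$
for all $n$ and $g$, then $C-C\subseteq C'-C'$ in $A(C,C')$.
\end{itemize}
\end{theo}

\begin{proof}
We prove (ii) by contradiction. Put $A:=A(C,C')$ and suppose that there is $f_0\in\calO_{A,0}$ which vanishes on $C'-C'$ but not on $C-C$. The proof of (i) is the same, with $A:=A(C)$, $f_0:=1$, and all the primed terms omitted.

\textit{Step 1.} The map $\nu$ lifts to compatible $T_n$-equivariant maps $C_n\to A_n$. Their differences identify $C^2\times_AA_n$ with the quotient of $C_n^2$ by the diagonal action of $T_n$. Let $s_n$ be the $2$-form on this quotient obtained as the trace of $\eta_n\boxtimes\theta_n$, and define $s'_n$ in the same way. The pairs $(s_n,s'_n)$ are trace-compatible sections of $\calM:=\delta_*\omega_{C^2}\oplus\delta'_*\omega_{C'^2}$.

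Restriction gives a continuous $\widehat\calO_{A,0}$-linear map $\widehat M\to M(C)\oplus M(C')$. It sends the germ of $(s_n,s_n')$ at $g$ to a pair $(m_{n,g},m'_{n,g})$, where $m_{n,g}$ is the trace of $g^*\eta_n\boxtimes\theta_n$ along $\widehat\Delta_{C_n}\to\widehat\Delta_C$. In particular,
$$\kappa(m_{n,g})=m_{n,g},\qquad\lambda_\xi(m_{n,g})=\langle g^*\eta_n,\theta\rangle_\xi,$$
and similarly for $C'$. Let $\Lambda\subseteq M(C)\oplus M(C')$ be the closure of the $K$-span of these pairs. It is stable under $\kappa$ and killed by $\lambda_\xi-\lambda_{\xi'}$. By Proposition \ref{density:p} and continuity, it is stable under the $p^a$-th powers of the elements of $\widehat\calO_{A,0}$, for some $a$.

\textit{Step 2.} We show that $\Lambda$ contains a pair $(m,m')$ with $m\neq0$. Choose points $x,y\in\varprojlim C_n(K)$ such that $\eta_n(x)\neq0$ and $\theta_n(y)\neq0$ for some $n$, and trivialise the cotangent spaces of $C$ at their images. The elements $\varprojlim\sum_g\eta_n(gx)g$ and $\varprojlim\sum_g\theta_n(gy)g^{-1}$ of the domain $R$ are non-zero, hence so is their product. Its coefficients $\sum_h\eta_n(ghx)\theta_n(hy)$ are values of $s_n$, so $s_n\neq0$ for some $n$. As $C_n^2/T_n$ is irreducible, $m_{n,1}\neq0$.

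\textit{Step 3.} We show that there are $0\neq c\in O(C)$ and $e\geq0$ such that $(cb)^{p^e}$ lies in the image of $\widehat\calO_{A,0}$ for every $b\in O(C)$. The homomorphism $A(C)\to A$ is the composition of a radicial isogeny, an étale isogeny and a closed immersion, so it is enough to prove this with $A(C)$ in place of $A$. Let $O_0$ be the local ring of $C-C\subseteq A(C)$ at $0$ and let $O_1$ be the stalk of $\delta_*\calO$. Since $C$ is separating, $O_0\subseteq O_1$ is a finite extension of domains which is purely inseparable on fraction fields. Clearing the denominators of a finite set of generators, we find $0\neq c\in O_0$ and $e$ such that $(cb)^{p^e}\in O_0$ for all $b\in O_1$. Moreover, $\nu$ is generically injective, so $\Delta$ is a connected component of $\delta^{-1}(0)$. By the theorem on formal functions, $O(C)$ is a direct factor of $O_1\otimes_{O_0}\widehat O_0$. The claim follows.

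\textit{Step 4.} Given $b\in O(C)$, choose $f\in\widehat\calO_{A,0}$ with image $(cb)^{p^e}$. Then $\Lambda$ contains
$$\kappa^{a+e}\big((f_0^{p^e}f)^{p^a}(m,m')\big)=(bcf_0m,0).$$
Therefore $\lambda_\xi(\kappa^n(bcf_0m))=0$ for all $b$ and $n$. Since $cf_0m\neq0$, this contradicts Lemma \ref{diagonal:l}.
\end{proof}

\section{Minimal slopes and Kodaira--Spencer classes}\label{slopes:s}

\subsection{Homomorphisms of Tate modules}
By Kedlaya's full faithfulness theorem \cite{Ked04}, we may regard overconvergent $F$-isocrystals as a full subcategory of the convergent ones. We use the following form of the minimal slope theorem.

\begin{theo}[{\cite[Theorem 1.2.2]{DA23}}]\label{hull:t}
Let $\calE$ be an overconvergent $F$-isocrystal with constant slopes on a smooth variety over a perfect field. Let $\calN\subseteq\calE$ be a convergent subobject and let $\overline\calN$ be the smallest overconvergent subobject containing it. The slope filtrations of $\calN$ and $\overline\calN$ have the same first step.
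\end{theo}

For an abelian variety $B$ over $k$ we write $T_pB:=\varprojlim B[p^n](K)$.

\begin{prop}\label{tate:p}
Let $B_1$ and $B_2$ be abelian varieties over $k$ and let $h:T_pB_1\to T_pB_2$ be $\Gamma_k$-equivariant. For some $e\geq0$, the map $p^eh$ is induced by a homomorphism $B_1[p^\infty]\to B_2[p^\infty]$ over $k$.
\end{prop}

\begin{proof}
Spread out $B_1$ and $B_2$ to abelian schemes with constant Newton polygons over a smooth variety $S_0/\F_q$, such that $S:=(S_0)_{\F}$ has function field $k$. Let $\calE_i$ be their contravariant Dieudonné $F$-isocrystals on $S_0$. They are overconvergent \cite{Ete02} and semi-simple as overconvergent objects (see \cite{Pal22} and \cite[§4.2.2]{AD22}). Under the equivalence of \cite{Cre87}, the unit-root subobject $\calE_i^0$ corresponds to the dual of $V_i:=T_pB_i\otimes\Q_p$.

The space $H:=\Hom_{\Gamma_k}(V_1,V_2)$ is a representation of $\Gal(\F/\F_q)$. Its dual defines a constant unit-root $F$-isocrystal $\calH$, and the evaluation map $H\otimes V_1\to V_2$ gives a morphism $u:\calE_2^0\to\calH\otimes\calE_1^0$. We claim that $u$ extends to a morphism $\calE_2\to\calH\otimes\calE_1$.

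To prove this, we may discard the irreducible overconvergent summands of $\calE_1$ and $\calE_2$ which have only positive slopes. Then every non-zero overconvergent subobject $\calE'\subseteq\calH\otimes\calE_1$ has a unit-root part, because $\calH^\vee\otimes\calE'$ has non-zero image in $\calE_1$. Let $\calN\subseteq\calE_2\oplus(\calH\otimes\calE_1)$ be the graph of $u$. By Theorem \ref{hull:t}, the unit-root part of $\overline\calN$ is $\calN$. Hence the kernel and the cokernel of $\overline\calN\to\calE_2$ are overconvergent and have no unit-root part, so they vanish. Thus $\overline\calN$ is the graph of an extension of $u$.

Over $S$ the $F$-isocrystal $\calH$ is trivial, and evaluating at $h$ gives a morphism $\calE_2|_S\to\calE_1|_S$ which induces $h$. We conclude by the full faithfulness of the Dieudonné functor over $S$ \cite[Main Theorem 1]{dJ95}.
\end{proof}

\subsection{Comparison of the pairings}
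Let $\partial:k^{\sep}\to K$ be a derivation. For an object over $k^{\sep}$, base change along $x\mapsto x+\partial(x)\epsilon$ gives a deformation over $K[\epsilon]$, where $\epsilon^2=0$. For a curve $C$ we write $\xi_C\in H^1(C_K,\omega^{-1})$ for the class of this deformation. Every finite étale cover of $C_K$ descends to $k^{\sep}$, and its class is the inverse image of $\xi_C$.

\begin{prop}\label{relation:p}
Let $X$ and $Y$ be curves over $k^{\sep}$ and let $h:\pi(X)^{\ab}\to\pi(Y)^{\ab}$ be equivariant for an open subgroup of $\Gamma_k$. The pairs $(\eta,\eta')\in\Log(Y_K)\oplus\Log(X_K)$ such that
$$\langle\xi_Y,\eta\,h(\theta')\rangle=\langle\xi_X,\eta'\theta'\rangle\quad\text{for all }\theta'\in\Log(X_K)$$
form an $\F_p$-vector space of dimension at least $\gamma(Y)$.
\end{prop}

\begin{proof}
We begin with a first-order computation from Serre--Tate theory (cf. \cite{Kat81}). Let $\calG$ be a $p$-divisible group over $k^{\sep}$. A point $z\in\calG[p](K)$ lifts to a $K[\epsilon]$-point $\tilde z$ of the deformation of $\calG$, and $p\tilde z\in\Lie\calG_K$ does not depend on the lift. We get a map
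$$\mathrm{ks}:\calG[p](K)\to\Lie\calG_K,$$
functorial in $\calG$.

Suppose that $\calG=\calG_C:=\Pic^0_C[p^\infty]$ for a curve $C$. Represent $z$ by a cocycle $g_{ij}$ on an affine cover, with $g_{ij}^p=f_j/f_i$. The forms $df_i/f_i$ glue to a form $\eta_z$, and $z\mapsto\eta_z$ is an isomorphism $\calG_C[p](K)\simeq\Log(C_K)$ \cite{Ser58}. Local trivialisations of the deformation of $C$ give liftings $\iota_i$ of functions, with $\iota_jf=\iota_if+\epsilon\,\xi_{ij}(f)$ for a cocycle $\xi_{ij}$ representing $\xi_C$. For any lift $\tilde g_{ij}$ we have
$$\tilde g_{ij}^{\,p}=\frac{\iota_if_j}{\iota_if_i}=\frac{\iota_jf_j}{\iota_if_i}\Big(1-\epsilon\,\frac{\xi_{ij}(f_j)}{f_j}\Big).$$
Hence $\mathrm{ks}(z)=-\xi_C\cup\eta_z$ in $H^1(C_K,\calO)$.

The multiplicative part of $\calG_C$ is $\Hom(\pi(C)^{\ab},\mu_{p^\infty})$. By Proposition \ref{tate:p}, applied over a finite separable extension of $k$, and Cartier duality, there is a homomorphism $\varphi:\calG_Y\to\calG_X$ over $k^{\sep}$ which restricts to $p^eh^*$ on multiplicative parts. Let $\calG\subseteq\calG_Y\times\calG_X$ be the image of $(p^e,\varphi)$. It is a $p$-divisible group over $k^{\sep}$ isogenous to $\calG_Y$, so $\calG[p](K)$ has dimension $\gamma(Y)$. Its multiplicative part is the graph of $h^*$.

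Consequently $\Lie\calG_K\subseteq H^1(Y_K,\calO)\oplus H^1(X_K,\calO)$ is the sum of a Frobenius-nilpotent subspace and the graph of $h^*:H^1(Y_K,\F_p)\otimes K\to H^1(X_K,\F_p)\otimes K$. It is therefore orthogonal to $(h(\theta'),-\theta')$ for every $\theta'\in\Log(X_K)$. If $(\eta,\eta')$ corresponds to a point of $\calG[p](K)$, then $(\xi_Y\cup\eta,\xi_X\cup\eta')\in\Lie\calG_K$ by the functoriality of $\mathrm{ks}$. This gives the required equality.
\end{proof}

\begin{defi}
Let $X$ and $Y$ be smooth projective varieties over $K$. A homomorphism $\pi(X)\to\pi(Y)$, or $\Pi(X)\to\Pi(Y)$, is \textit{potentially equivariant} if its conjugacy class is fixed by an open subgroup of $\Gamma_k$. This does not depend on the choice of models over a finite extension of $k$.
\end{defi}

\begin{rema}\label{potential:r}
Homomorphisms induced by morphisms are potentially equivariant, and the property is stable under composition. It also passes to finite étale covers. Indeed, let $\beta:N'\to N$ be the restriction of a potentially equivariant homomorphism to open subgroups. The transforms of $\beta$ by a small open subgroup of $\Gamma_k$ are conjugate to $\beta$ in the ambient group. They fall into finitely many $N$-conjugacy classes, so the stabiliser of the class of $\beta$, which is closed, is open.
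\end{rema}

\begin{theo}\label{inclusion:t}
Let $X$ and $Y$ be curves over $k^{\sep}$ with $\gamma(Y)\geq2$ and with $\xi_X$ and $\xi_Y$ non-zero. Let $\alpha:\pi(X)\to\pi(Y)$ be a potentially equivariant surjection and put $T:=\pi(Y)^{\ab}$. If the $T$-curves $X_K$ and $Y_K$ are separating, then $Y_K-Y_K\subseteq X_K-X_K$ in $A(Y_K,X_K)$.
\end{theo}

\begin{proof}
We omit the subscript $K$. The homomorphism $\alpha$ induces $T$-equivariant surjections $\Log(X_n)\to\Log(Y_n)$ compatible with the traces. As these groups are finite, we get a surjection $\alpha_*:\Log^\infty(X)\to\Log^\infty(Y)$. Let $S$ be the $T$-module of pairs $(\eta,\eta')\in\Log_\infty(Y)\oplus\Log_\infty(X)$ such that
$$\langle\eta,\alpha_*\theta'\rangle_{\xi_Y}=\langle\eta',\theta'\rangle_{\xi_X}\quad\text{for all }\theta'\in\Log^\infty(X).$$
By Remark \ref{potential:r}, Proposition \ref{relation:p} applies to $X_n$ and $Y_n$. It gives $\dim S^{p^nT}\geq\gamma(Y_n)\geq|T_n|$. Lemma \ref{norms:l} then provides a non-zero pair $(\eta,\eta')\in\Log^\infty(Y)\oplus\Log^\infty(X)$ whose components lie in $S$. By the same lemma, we can choose $\theta'$ such that $\theta:=\alpha_*\theta'$ is non-zero. For all $n$ and $g$ we have
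$$\langle g^*\eta_n,\theta\rangle_{\xi_Y}=\langle g^*\eta'_n,\theta'\rangle_{\xi_X}.$$
If $\eta=0$, then $\eta'\neq0$, which contradicts Theorem \ref{key:t}(i) for $X$. Thus $\eta\neq0$, and we conclude by Theorem \ref{key:t}(ii).
\end{proof}

\section{Non-abelian towers}\label{towers:s}

In this section $G$ is a free pro-$p$ group of finite rank at least $2$. If $C$ is a $G$-curve and $N\subseteq G$ is open and normal, then $C_N:=\widetilde C/N$ is an $N^{\ab}$-curve.

\subsection{A lemma on free pro-\texorpdfstring{$p$}{p} groups}
For $x\in G$ and an open subgroup $U$, choose $m\geq1$ with $x^m\in U$. We denote by $[x]_U\in U^{\ab}\otimes\Q_p$ the class of $x^m$ divided by $m$. It does not depend on $m$.

\begin{lemm}\label{group:l}
Let $H$ be a profinite group and let $a,b,c:H\to G$ be homomorphisms such that $a$ has open image. If $[a(h)]_U=[b(h)]_U-[c(h)]_U$ for all $h\in H$ and all open $U\subseteq G$, then $c$ is trivial and $a=b$.
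\end{lemm}

\begin{proof}
Fix $h\in H$ and let $G_0$ be the subgroup generated by $x:=a(h)$, $y:=b(h)$ and $z:=c(h)$. It is free. As in the pro-$p$ version of M.~Hall's theorem, the finite group $G_0^{\ab}/p$ is the inverse limit of the groups $U^{\ab}/p$ for $U\supseteq G_0$ open, so it injects into one of them. Fix such a $U$. The relation $[x]_U=[y]_U-[z]_U$ holds in the torsion-free group $U^{\ab}$, so $G_0$ has rank at most $2$.

Suppose that the rank is $2$. Then $x$ and $y$ belong to a basis of $U$. Let $U'$ be the kernel of the map $U\to\Z/p$ which sends $y$ to $1$ and the other basis elements to $0$. Both $y$ and $z$ generate $U/U'$, so $[y]_{U'}$ and $[z]_{U'}$ are fixed by conjugation by $U$. Hence $[x]_{U'}=[yxy^{-1}]_{U'}$. This is impossible, because $x$ and $yxy^{-1}$ are distinct elements of the Schreier basis of $U'$.

Therefore $G_0$ is procyclic. It injects into $U^{\ab}$, so $b(h)=a(h)c(h)$. Since this holds for all $h$ and $b$ is a homomorphism, the images of $a$ and $c$ commute. By §\ref{free:ss}, $c$ is trivial.
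\end{proof}

\subsection{Primitive curves}

\begin{defi}
A $G$-curve $(C,\psi)$ is \textit{primitive} if any two non-constant morphisms $u,v:D\to C$ from a curve $D$ such that $\psi u_*\sim\psi v_*$ are equal.
\end{defi}

Let $C$ be a $T$-curve, where $T$ has rank at least $2$. The curve $\nu(C)$ generates $A(C)$, which has dimension at least $2$, so its stabiliser $\mathrm{St}\subseteq A(C)(K)$ is finite. We denote by $E(C)\subseteq K(C)$ the function field of the image of $C$ in $A(C)/\mathrm{St}$.

\begin{lemm}\label{field:l}
Let $C$ be a $T$-curve, where $T$ has rank at least $2$.
\begin{itemize}
\item[(i)] If $f:C'\to C$ is a non-constant morphism from a $T'$-curve, compatible with a homomorphism $T'\to T$, then $f^*E(C)\subseteq E(C')$.
\item[(ii)] Two non-constant morphisms $u,v:D\to C$ agree on $E(C)$ if and only if they induce the same homomorphism $\pi(D)\to T$.
\end{itemize}
\end{lemm}

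\begin{proof}
In (i), $f$ induces a homomorphism $A(C')\to A(C)$ which maps $\nu(C')$ onto a translate of $\nu(C)$, hence one stabiliser into the other. In (ii), $u$ and $v$ agree on $E(C)$ if and only if $\nu u-\nu v$ takes values in $\mathrm{St}$, that is, if and only if it is constant. This means that the image $B$ of the induced map $J_D\to A(C)$ is zero. As $\pi(D)\to\pi(B)$ has open image and $A(C)$ is non-degenerate, this happens if and only if $\psi u_*=\psi v_*$.
\end{proof}

\begin{lemm}\label{descent:l}
Let $\widetilde C\to C$ be a connected pro-étale Galois cover of a curve, with non-trivial torsion-free group $P$. Let $K\subseteq\widetilde E\subseteq K(\widetilde C)$ be a $P$-stable field on which $P$ acts faithfully. Then $\widetilde E^P$ is the function field of a curve $Z$, and $\widetilde C$ is the pullback along $C\to Z$ of a pro-étale $P$-cover with function field $\widetilde E$.
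\end{lemm}

\begin{proof}
The extension $\widetilde E/\widetilde E^P$ is Galois with group $P$, so $\widetilde E^P$ is a subfield of $K(C)$ different from $K$. By faithfulness, $K(\widetilde C)=K(C)\widetilde E$. The inertia groups of $\widetilde E/K(Z)$ become trivial over the finite extension $K(C)$. They are therefore finite, hence trivial.
\end{proof}

\begin{lemm}\label{samerank:l}
If $f:Y\to Z$ is a non-constant morphism of curves and $\gamma(Z)\geq\gamma(Y)\geq2$, then $f_*:\pi(Y)\to\pi(Z)$ is an isomorphism.
\end{lemm}

\begin{proof}
The image is open, say of index $d$, and $d(\gamma(Z)-1)+1\leq\gamma(Y)$. Thus $f_*$ is a surjection between free pro-$p$ groups of the same finite rank.
\end{proof}

\begin{prop}\label{primitive:p}\
\begin{itemize}
\item[(i)] For every $G$-curve $(C,\psi)$ there are a primitive $G$-curve $(C_1,\psi_1)$ and a non-constant morphism $f:C\to C_1$ with $\psi\sim\psi_1f_*$.
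\item[(ii)] Primitivity is preserved by algebraically closed extensions of $K$.
\item[(iii)] A curve $Y$ with $\gamma(Y)\geq2$ is $p$-minimal if and only if it is primitive as a $\pi(Y)$-curve.
\item[(iv)] If $Y$ is $p$-minimal, so is the cover attached to any open subgroup of $\pi(Y)$.
\end{itemize}
\end{prop}

\begin{proof}
By Lemma \ref{field:l}(i), the fields $E(C_N)$ are $G$-stable and increase as $N$ decreases. By Lemma \ref{field:l}(ii) and §\ref{free:ss}, $G/N$ acts faithfully on $E(C_N)$. We apply Lemma \ref{descent:l} to their union $\widetilde E$ and obtain a morphism $C\to C_\flat$ through which $\psi$ factors.

We claim that $C$ is primitive if and only if $C\to C_\flat$ is radicial. If it is not radicial, the two projections of a non-diagonal component of $C\times_{C_\flat}C$ show that $C$ is not primitive. Conversely, let $u,v:D\to C$ satisfy $\psi u_*\sim\psi v_*$. The torsors $u^*\widetilde C$ and $v^*\widetilde C$ are isomorphic. A connected component $\widetilde D$ of this torsor has two maps $\tilde u,\tilde v$ to $\widetilde C$, equivariant for the same homomorphism $\rho:\pi(D)\to G$. By Lemma \ref{field:l}(ii), applied at every level $N$, they agree on $\widetilde E$. Hence $u$ and $v$ have the same composition with $C\to C_\flat$, which proves the claim.

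The claim gives (ii), because the construction of $C_\flat$ commutes with extensions of $K$. If $C$ is not primitive, then $C_\flat$ has smaller genus, since $\gamma(C_\flat)$ is at least the rank of $G$. This gives (i) by induction, and it shows that $p$-minimal curves are primitive. If $Y$ is not $p$-minimal, Lemma \ref{samerank:l} gives a non-radicial map $Y\to Z$ which is an isomorphism on $\pi$. As above, $Y$ is then not primitive. This proves (iii).

For (iv), let $u,v$ be non-constant morphisms from $D$ to the cover with $u_*\sim v_*$, and take $\tilde u,\tilde v$ and $\rho$ as before. As $Y$ is primitive, $\tilde v=g\tilde u$ for some $g\in\pi(Y)$. Then $g$ centralises the open image of $\rho$, so $g=1$ and $u=v$.
\end{proof}

\subsection{From surfaces to curves}
Let $(C,\psi)$ and $(C',\psi')$ be $G$-curves, and put $A_N:=A(C_N,C'_N)$. We form the fibre product $C_N^2\times_{A_N}C_N'^2$ using the two difference maps, and we denote by $x_1,\dots,x_4$ its four projections. Let $\frakS_N$ be the finite set of its irreducible components which dominate $C_N^2$. It is non-empty if and only if $C_N-C_N\subseteq C'_N-C'_N$.

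The images of $C_N$ and $C_N'$ in $A_N$ have finite stabilisers, so each difference map has only finitely many fibres of positive dimension. Therefore the elements of $\frakS_N$ are surfaces, and taking images makes $(\frakS_N)$ an inverse system.

\begin{lemm}\label{surfaces:l}
Let $(\Sigma_N)\in\varprojlim\frakS_N$. The image of $(x_1,x_3):\Sigma_G\to C\times C'$ has dimension $1$, and the projections $u,v$ from its normalisation to $C,C'$ are non-constant and satisfy $\psi u_*\sim\psi'v_*$. The same holds for $(x_2,x_4)$.
\end{lemm}

\begin{proof}
Let $L$ be the function field of $\Sigma_G$. The generic points of the $\Sigma_N$ define a point of $\widetilde C^2\times\widetilde C'^2$ with values in $L^{\sep}$, hence a homomorphism $\Gal(L^{\sep}/L)\to G^4$. Let $H$ be its image. Then $H\cap N^4$ is the image of the Galois group of $K(\Sigma_N)$. On $\Sigma_N$ we have $\delta(x_1,x_2)=\delta'(x_3,x_4)$. Applying $\pi(A_N)\to N^{\ab}$, we find that every $h=(h_1,\dots,h_4)\in H\cap N^4$ satisfies $[h_1]_N-[h_2]_N=[h_3]_N-[h_4]_N$. Passing to powers of $h$, we deduce that
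$$[h_1]_U-[h_2]_U=[h_3]_U-[h_4]_U$$
for all $h\in H$ and all open $U\subseteq G$.

The image of $H$ under $h\mapsto(h_1,h_2)$ is open in $G^2$, because $\Sigma_G$ dominates $C^2$. Let $H_1$ and $H_2$ be the subgroups of $H$ defined by $h_2=1$ and by $h_1=1$, respectively. By Lemma \ref{group:l}, on $H_1$ we have $h_3=h_1$ and $h_4=1$, while on $H_2$ we have $h_4=h_2$ and $h_3=1$. The subgroup $H_1H_2$ is open in $H$. By §\ref{free:ss}, it follows that $h_1=h_3$ and $h_2=h_4$ on all of $H$.

In particular, the image of $H$ under $h\mapsto(h_1,h_3)$ is not open, so $(x_1,x_3)$ is not dominant. Its image has dimension $1$, as $x_1$ is non-constant. Let $D$ be its normalisation. Up to conjugation, $\psi u_*$ and $\psi'v_*$ agree on the image of $\Gal(L^{\sep}/L)$, which is open in $\pi(D)$. Hence they agree everywhere, and $v$ is non-constant too. The argument for $(x_2,x_4)$ is the same.
\end{proof}

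\begin{prop}\label{correspondence:p}\
\begin{itemize}
\item[(i)] If $C_N-C_N\subseteq C'_N-C'_N$ for all sufficiently small $N$, there are a curve $D$ and non-constant morphisms $u:D\to C$ and $v:D\to C'$ such that $\psi u_*\sim\psi'v_*$.
\item[(ii)] If $C$ is primitive, then $C_N$ is separating for all sufficiently small $N$.
\end{itemize}
\end{prop}

\begin{proof}
An inverse limit of non-empty finite sets is non-empty, so (i) follows from Lemma \ref{surfaces:l}.

For (ii) take $C'=C$, so that $A_N=A(C_N)$. We claim that the non-diagonal elements of the sets $\frakS_N$ form an inverse subsystem. Let $N'\subseteq N$ and suppose that $\Sigma\in\frakS_{N'}$ lies over the diagonal of $C_N^2\times C_N^2$. On $\Sigma$ we have $x_3=gx_1$ and $x_4=g'x_2$ for some $g,g'\in N/N'$, hence
$$\nu(x_1)-\nu(gx_1)=\nu(x_2)-\nu(g'x_2).$$
Since $x_1$ and $x_2$ are independent, both sides are constant. Thus $g$ and $g'$ act trivially on $(N')^{\ab}$, so they are trivial and $\Sigma$ is the diagonal. This proves the claim.

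By Lemma \ref{surfaces:l} and primitivity, the limit of this subsystem is empty. Hence the diagonal is the only element of $\frakS_N$ when $N$ is small, which means that $C_N$ is separating.
\end{proof}

\section{The anabelian conjecture}\label{proof:s}

\subsection{The case of curves}

\begin{lemm}\label{model:l}
Let $X$ and $Y$ be non-isotrivial curves of genus at least $2$ over $K$. After replacing them with suitable Frobenius twists $X^{(n)}$ and $Y^{(m)}$, with $m,n\in\Z$, there are models over $k^{\sep}$ and a derivation $\partial$ such that $\xi_X\neq0$ and $\xi_Y\neq0$. These classes remain non-zero on all étale Galois covers of $p$-power degree.
\end{lemm}

\begin{proof}
Choose a level structure on $Y$, and let $k_Y\subseteq K$ be the residue field of the corresponding point of the fine moduli scheme over $\F_p$. It is finitely generated and not contained in $\F=\bigcap_j(k^{\sep})^{p^j}$. Hence there is a smallest $m\in\Z$ such that $k_Y^{p^m}\subseteq k^{\sep}$. This inclusion defines a model of $Y^{(m)}$. By minimality, $k_Y^{p^m}$ is not contained in $(k^{\sep})^p$, so some derivation is non-zero on it. Such a derivation gives a non-zero tangent vector to the moduli scheme, that is, a non-zero class $\xi$. The same holds for $X$. Since a vector space is not the union of two proper subspaces, one derivation works for both curves.

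If $f:Y'\to Y_K$ is an étale Galois cover of $p$-power degree, then $f_*\calO/\calO$ is an iterated extension of copies of $\calO$. Its twist by $\omega^{-1}$ has no sections, so $f^*$ is injective on $H^1(\omega^{-1})$.
\end{proof}

\begin{theo}\label{curves:t}
Let $X$ and $Y$ be curves over $K$, with $Y$ non-isotrivial and $p$-minimal. Every potentially equivariant homomorphism $\alpha:\pi(X)\to\pi(Y)$ with open image is induced, up to conjugation, by a unique dominant $K$-morphism $X^{\perf}\to Y$.
\end{theo}

\begin{proof}
By Proposition \ref{primitive:p}(iii), $Y$ is primitive. This gives uniqueness, because any two such morphisms are defined on a finite radicial cover of $X$.

For existence, it is enough to find a curve $D$ and non-constant morphisms $u:D\to Y$ and $v:D\to X$ such that $u_*\sim\alpha v_*$. Indeed, we may then assume that $K(D)/K(X)$ is normal. For $\sigma\in\Aut(D/X)$ we have $(u\sigma)_*\sim u_*$, so $u\sigma=u$. Hence $u^*K(Y)$ is contained in a purely inseparable extension of $K(X)$, and this defines $f:X^{\perf}\to Y$. Up to conjugation, $f_*$ and $\alpha$ agree on an open subgroup, so they agree everywhere.

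To find $D$ we make some reductions. We replace $Y$ with the cover attached to the image of $\alpha$, using Remark \ref{potential:r}. This cover is $p$-minimal by Proposition \ref{primitive:p}(iv). It is non-isotrivial, for otherwise its Galois closure over $Y$ would be defined over $\F$ together with all its automorphisms, and so would $Y$. Thus we may assume that $\alpha$ is surjective, and we regard $X$ and $Y$ as $G$-curves for $G:=\pi(Y)$.

By Proposition \ref{primitive:p}(i), we can write $\alpha\sim\alpha_1f_*$, where $f:X\to X_1$ and $(X_1,\alpha_1)$ is primitive. The homomorphism $\alpha_1$ is potentially equivariant, because it is determined by its restriction to the open subgroup $f_*\pi(X)$. A curve $D$ for $X_1$ gives one for $X$ by taking a component of the fibre product. We may therefore assume that $X$ is primitive. We are also free to replace $X$ and $Y$ with Frobenius twists.

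Suppose first that $X$ is non-isotrivial, and choose models and a derivation as in Lemma \ref{model:l}. For $N$ small, $X_N$ and $Y_N$ are separating by Proposition \ref{correspondence:p}(ii). Theorem \ref{inclusion:t}, applied to $\pi(X_N)\to\pi(Y_N)=N$, gives $Y_N-Y_N\subseteq X_N-X_N$. Proposition \ref{correspondence:p}(i) then produces $D$.

It remains to rule out that $X$ is isotrivial. In that case an open subgroup of $\Gamma_k$ would have trivial outer action on $\pi(X)$, hence on its quotient $\pi(Y)$. Every automorphism of $\pi(Y)$ would be potentially equivariant. By the case just treated, with $Y$ in place of $X$, each would come from a morphism $Y^{\perf}\to Y$. As $K$ is countable, there are only countably many such morphisms, whereas $\pi(Y)$ has uncountably many outer automorphisms.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theo}\label{main:t}
A non-isotrivial curve $Y$ over $k$ is $p$-minimal if and only if the map
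$$\Hom_{k'}^{\dom}(X^{\perf},Y_{k'})\to\Hom^{\op}_{\Gamma_{k'}}(\pi(X),\pi(Y))$$
is bijective for every finite extension $k'/k$ and every smooth projective variety $X$ over $k'$.
\end{theo}

\begin{proof}
Suppose that $Y$ is $p$-minimal. We may assume that $k'=k$. If $X$ is a point, both sets are empty. If $X$ is a curve, the morphism given by Theorem \ref{curves:t} is $\Gamma_k$-invariant by uniqueness, so it descends and the map is bijective.

Let $X$ have dimension $d\geq2$. A general linear projection $X\dashrightarrow\mathbb P^{d-1}$ has as generic fibre a smooth projective curve $C$ over $k_1:=k(\mathbb P^{d-1})$, with $k_1(C)=k(X)$. As $C$ is a linear section of $X_{k_1}$, the map $\pi(C)\to\pi(X)$ is surjective. The curve $Y_{k_1}$ is non-isotrivial, and it is $p$-minimal by Proposition \ref{primitive:p}. By the case of curves, the restriction to $\pi(C)$ of an element $\alpha\in\Hom^{\op}_{\Gamma_k}(\pi(X),\pi(Y))$ comes from a unique point of $Y(k(X)^{\perf})$. This point is a rational map $X\dashrightarrow Y^{(m)}$, which is a morphism because $X$ is smooth and $Y$ has positive genus. It induces $\alpha$, since it does so on $\pi(C)$.

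Conversely, suppose that $Y$ is not $p$-minimal. It has positive genus, as it is non-isotrivial. If $\gamma(Y)=0$, the trivial homomorphism is open, and surjectivity fails for $X=\mathbb P^1$. If $\gamma(Y)=1$, it fails for $X=Y$, because all the uncountably many automorphisms of $\Z_p$ are equivariant. If $\gamma(Y)\geq2$, Lemma \ref{samerank:l} gives, over some $k'$, a morphism $Y\to Z$ to a curve of smaller genus which induces an isomorphism on $\pi$. The inverse isomorphism is equivariant, but $Z$ dominates no Frobenius twist of $Y$.
\end{proof}

\begin{coro}\label{isom:c}
Let $X$ and $Y$ be $p$-minimal curves over $k$, with $Y$ non-isotrivial. Every $\Gamma_k$-equivariant outer isomorphism $\pi(X)\simeq\pi(Y)$ is induced by a $k$-isomorphism $X^{(n)}\simeq Y^{(m)}$ for some $m,n\geq0$.
\end{coro}

\begin{proof}
By Theorem \ref{main:t}, it is induced by a morphism $f:X\to Y^{(m)}$. The $p$-ranks are equal and $X$ is $p$-minimal, so the genera are equal. Hence $f$ is radicial, and it is the composition of a relative Frobenius and an isomorphism.
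\end{proof}

\subsection{The profinite fundamental group}
For a curve $Y$ over $K$ and an open subgroup $N\subseteq\Pi(Y)$, we write $Y_N$ for the corresponding cover. We use the following theorem of Raynaud \cite[Théorème 4.3.1]{Ray82}: for every sufficiently large prime $\ell$, a curve of genus $g\geq2$ has a connected cyclic étale cover of degree $\ell$ such that the new part of its Jacobian is ordinary. This cover has $p$-rank at least $(\ell-1)(g-1)$.

\begin{lemm}\label{cofinal:l}
Let $Y$ be a curve of genus at least $2$ over $K$. The open normal subgroups $N\subseteq\Pi(Y)$ such that $Y_N$ is $p$-minimal form a basis of neighbourhoods of $1$.
\end{lemm}

\begin{proof}
Put $\Pi:=\Pi(Y)$. By Raynaud's theorem, $\gamma(Y_N)\geq2$ for $N$ small. For such normal $N$ we regard $Y_N$ as a $\pi(Y_N)^{\ab}$-curve, and we let $\widetilde E$ be the increasing union of the fields $E(Y_N)$.

Let $H$ be the kernel of the action of $\Pi$ on $\widetilde E$. By Lemma \ref{field:l}(ii), it acts trivially on all these groups $\pi(Y_N)^{\ab}$. Taking coinvariants, we get $\gamma(Y_U)=\gamma(Y_{HU})$ for every open subgroup $U$. Suppose that $H\neq1$, and choose an open $U_0$ which does not contain $H$. Let $g_0$ be the genus of $Y_{U_0}$ and let $U\subseteq U_0$ be a subgroup of index $\ell$ given by Raynaud's theorem. Since $[HU:U]\geq2$, the curve $Y_{HU}$ has genus at most $\ell(g_0-1)/2+1$. Its $p$-rank is at least $(\ell-1)(g_0-1)$, which is absurd for large $\ell$. Thus $H=1$.

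The group $\Pi$ has finite cohomological dimension, so it is torsion-free. Lemma \ref{descent:l} gives a morphism $Y\to Z$ and a surjection $\Pi(Z)\to\Pi$. The genus of $Z$ is then at least that of $Y$, so $Y\to Z$ is radicial.

For $N$ small, $E(Y_N)$ contains $K(Z)$. Hence $E(Y_N)=\widetilde E^{N'}$ for an open normal subgroup $N'\supseteq N$, and $K(Y_{N'})$ is purely inseparable over $E(Y_N)$. The subgroups $N'$ form a basis of neighbourhoods of $1$, because the fields $E(Y_N)$ exhaust $\widetilde E$. As $N'$ acts trivially on $\pi(Y_N)^{\ab}$, we have $\gamma(Y_{N'})=\gamma(Y_N)$, and $\pi(Y_N)\simeq\pi(Y_{N'})$ by Lemma \ref{samerank:l}.

Let $u,v:D\to Y_{N'}$ be non-constant with $u_*\sim v_*$. After replacing $D$ with a finite cover, they lift to $Y_N$, and the lifts agree on $E(Y_N)$ by Lemma \ref{field:l}(ii). Hence $u=v$. Therefore $Y_{N'}$ is primitive, so it is $p$-minimal.
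\end{proof}

\begin{theo}\label{profinite:t}
Let $Y$ be a non-isotrivial curve of genus at least $2$ over $k$. For every smooth projective variety $X$ over $k$, the map
$$\Hom_k^{\dom}(X^{\perf},Y)\to\Hom^{\op}_{\Gamma_k}(\Pi(X),\Pi(Y))$$
is bijective.
\end{theo}

\begin{proof}
By Galois descent, it suffices to show that over $K$ every potentially equivariant $\alpha:\Pi(X)\to\Pi(Y)$ with open image comes from a unique dominant morphism. As in the proof of Theorem \ref{curves:t}, the finite étale covers of $Y$ are non-isotrivial.

Suppose that two morphisms induce $\alpha$. Choose $N$ with $Y_N$ $p$-minimal, and let $X_N$ be the cover attached to $\alpha^{-1}(N)$. The two morphisms have lifts $X_N^{\perf}\to Y_N$ which induce the same outer homomorphism. These lifts are equal by Theorem \ref{main:t}, which proves uniqueness.

For existence we may assume that $\alpha$ is surjective. For each $N$ as in Lemma \ref{cofinal:l}, Remark \ref{potential:r} and Theorem \ref{main:t} give a unique morphism $f_N:X_N^{\perf}\to Y_N$ which induces the map $\pi(X_N)\to\pi(Y_N)$ defined by $\alpha$. By the uniqueness in Theorem \ref{main:t}, the $f_N$ commute with the action of $\Pi(Y)/N$ and are compatible as $N$ varies. They descend to a morphism $f:X^{\perf}\to Y$, and they identify the pullback of the universal cover of $Y$ with the torsor defined by $\alpha$. Hence $f_*\sim\alpha$.
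\end{proof}

\begin{thebibliography}{Mum70}

\bibitem[AD22]{AD22} E. Ambrosi and M. D'Addezio, \emph{Maximal tori of monodromy groups of $F$-isocrystals and an application to abelian varieties}, Algebr. Geom. \textbf{9} (2022).

\bibitem[Bau25]{Bau25} J. Baudin, \emph{Generic vanishing theory in positive characteristic}, arXiv:2507.00771.

\bibitem[Cre84]{Cre84} R. Crew, \emph{Etale $p$-covers in characteristic $p$}, Compositio Math. \textbf{52} (1984).

\bibitem[Cre87]{Cre87} R. Crew, \emph{$F$-isocrystals and $p$-adic representations}, Proc. Sympos. Pure Math. \textbf{46}, Part 2 (1987).

\bibitem[DA23]{DA23} M. D'Addezio, \emph{Parabolicity conjecture of $F$-isocrystals}, Ann. of Math. \textbf{198} (2023).

\bibitem[dJ95]{dJ95} A. J. de Jong, \emph{Crystalline Dieudonné module theory via formal and rigid geometry}, Publ. Math. IHÉS \textbf{82} (1995).

\bibitem[Ete02]{Ete02} J.-Y. Étesse, \emph{Descente étale des $F$-isocristaux surconvergents et rationalité des fonctions $L$ de schémas abéliens}, Ann. Sci. École Norm. Sup. \textbf{35} (2002).

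\bibitem[Gro97]{Gro97} A. Grothendieck, \emph{Brief an G. Faltings}, in Geometric Galois Actions 1, London Math. Soc. Lecture Note Ser. \textbf{242} (1997).

\bibitem[HP16]{HP16} C. Hacon and Zs. Patakfalvi, \emph{Generic vanishing in characteristic $p>0$ and the characterization of ordinary abelian varieties}, Amer. J. Math. \textbf{138} (2016).

\bibitem[Kat81]{Kat81} N. Katz, \emph{Serre--Tate local moduli}, in Surfaces algébriques, Lecture Notes in Math. \textbf{868} (1981).

\bibitem[Ked04]{Ked04} K. Kedlaya, \emph{Full faithfulness for overconvergent $F$-isocrystals}, in Geometric Aspects of Dwork Theory, de Gruyter (2004).

\bibitem[Ked22]{Ked22} K. Kedlaya, \emph{Notes on isocrystals}, J. Number Theory \textbf{237} (2022).

\bibitem[Moc99]{Moc99} S. Mochizuki, \emph{The local pro-$p$ anabelian geometry of curves}, Invent. Math. \textbf{138} (1999).

\bibitem[Moc07]{Moc07} S. Mochizuki, \emph{Absolute anabelian cuspidalizations of proper hyperbolic curves}, J. Math. Kyoto Univ. \textbf{47} (2007).

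\bibitem[Mum70]{Mum70} D. Mumford, \emph{Abelian Varieties}, Oxford University Press (1970).

\bibitem[Pal22]{Pal22} A. Pál, \emph{The $p$-adic monodromy group of abelian varieties over global function fields of characteristic $p$}, Doc. Math. \textbf{27} (2022).

\bibitem[Ray82]{Ray82} M. Raynaud, \emph{Sections des fibrés vectoriels sur une courbe}, Bull. Soc. Math. France \textbf{110} (1982).

\bibitem[RZ10]{RZ10} L. Ribes and P. Zalesskii, \emph{Profinite Groups}, second edition, Springer (2010).

\bibitem[ST09]{ST09} M. Sa\"idi and A. Tamagawa, \emph{A prime-to-$p$ version of Grothendieck's anabelian conjecture for hyperbolic curves over finite fields of characteristic $p>0$}, Publ. Res. Inst. Math. Sci. \textbf{45} (2009).

\bibitem[ST11]{ST11} M. Sa\"idi and A. Tamagawa, \emph{On the Hom-form of Grothendieck's birational anabelian conjecture in positive characteristic}, Algebra Number Theory \textbf{5} (2011).

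\bibitem[Ser58]{Ser58} J.-P. Serre, \emph{Sur la topologie des variétés algébriques en caractéristique $p$}, Symposium internacional de topología algebraica, Mexico (1958).

\bibitem[Sti02a]{Sti02a} J. Stix, \emph{Affine anabelian curves in positive characteristic}, Compositio Math. \textbf{134} (2002).

\bibitem[Sti02b]{Sti02b} J. Stix, \emph{Projective anabelian curves in positive characteristic and descent theory for log-étale covers}, Bonner Math. Schriften \textbf{354} (2002).

\bibitem[Tam97]{Tam97} A. Tamagawa, \emph{The Grothendieck conjecture for affine curves}, Compositio Math. \textbf{109} (1997).

\bibitem[Tsj24]{Tsj24} S. Tsujimura, \emph{Grothendieck conjecture for hyperbolic curves over finitely generated fields of positive characteristic via compatibility of cyclotomes}, preprint (2024).

\bibitem[Tsu23]{Tsu23} N. Tsuzuki, \emph{Minimal slope conjecture of $F$-isocrystals}, Invent. Math. \textbf{231} (2023).

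\end{thebibliography}
\end{document}
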